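# Pluricanonical maps of threefolds of general type are birational from degree thirty

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $m$-canonical map of every smooth complex projective threefold of general type is birational for all $m\ge30$. The best previous bound was $57$, and the optimal bound is at least $27$. We obtain the bound $27$ when $\chi(\mathcal O)\le1$, where it is sharp, and whenever the canonical volume is at least $1/304$.

## 1. Introduction

Let $r_n$ be the least integer such that the $m$-canonical map $\varphi_m$ of every smooth complex projective $n$-fold of general type is birational onto its image for all $m\ge r_n$. It exists by [HM, Ta, Ts]. Classically $r_1=3$, and $r_2=5$ by Bombieri [B].

The basic problem in the explicit geometry of threefolds of general type is to find $r_3$ and the minimal canonical volume [CC3, Open problem 1.1]. Bie, Du and Yu recently settled the second part: $\operatorname{vol}\ge1/420$ [BDY1]. The previous bound was $1/1680$ [CC3].

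For the first part, the hypersurface $X_{46}\subset\mathbb P(4,5,6,7,23)$ has $\chi(\mathcal O)=1$ and nonbirational $\varphi_{26}$, so $r_3\ge27$ [IF]. J. A. Chen and M. Chen proved the upper bounds $126$, $73$ and $61$ [CC1, CC2, CC3]. The best known bound is M. Chen's $r_3\le57$ [C]. Even generic finiteness of $\varphi_m$ was known only for $m\ge38$ [Zh]. Under additional hypotheses, $\varphi_m$ was known to be birational:

- for $m\ge5$ if $q>0$ [CCCJ];
- for $m\ge14$ if $\chi(\mathcal O)\le0$ [CZ] or $p_g>0$ [Yu];
- for $m\ge40$ if $\chi(\mathcal O)=1$ [CC2].

In the following theorems, $Y$ is a smooth complex projective threefold of general type and $V=\operatorname{vol}(K_Y)$.

**Theorem A.** *The map $\varphi_m$ is birational for every $m\ge30$. Thus $27\le r_3\le30$.*

**Theorem B.** *If $\chi(\mathcal O_Y)\le1$, or if $V\ge1/304$, then $\varphi_m$ is birational for every $m\ge27$. For threefolds with $\chi(\mathcal O_Y)\le1$, the number $27$ is optimal.*

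**Theorem C.** *For $m\ge14$, the map $\varphi_m$ is birational whenever*
$$V>\frac{343}{3m^2(2m-7)}.$$

Theorem C is nearly sharp at $m=16$. There the threshold is about $1/56$, while $X_{30}\subset\mathbb P(2,3,4,5,15)$ has volume $1/60$ and nonbirational $\varphi_{16}$. At $m=14$ the threshold is $1/36$. Since $p_g>0$ implies $V\ge1/30$ [BDY3], this extends Yu's theorem.

We do not prove that $r_3=27$. Since $h^{2,0}\ge3$ implies $V\ge1/224$ [CJ, Theorem 2.6], the only cases left have $m\in\{27,28,29\}$, $\chi(\mathcal O_Y)\in\{2,3\}$ and $1/420\le V<1/304$.

Two recent preprints enter the proofs. Theorem A uses the bound $V\ge1/420$ of [BDY1], and Theorem B uses the description of the equality case in [BDY2]. Theorems C and D use neither. With the older bound $1/1680$, Theorem C already gives $r_3\le47$.

### The criterion

For rational numbers $1\le w_1\le w_2\le w_3$, put
$$a=w_1+w_2+w_3,\qquad \Pi=w_1w_2w_3,\qquad \Phi(v)=\frac{2v(1+v)^2}{\Pi}.$$
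We call the weights *admissible* if:

- **(A1)** $w_3\le2w_1$ and $2a\le9w_1$;
- **(A2)** $\Phi(w_1)\le\frac43$, $\Phi(w_2)\le\frac{14}3$ and $\Phi(w_3)\le\frac{26}3$;
- **(A3)** $(a+2)/w_{3-j}\le\frac52+2j$ for $j=0,1,2$.

**Theorem D.** *Assume $q(Y)=0$. If the weights are admissible and $V\Pi>2$, then $\varphi_m$ is birational for every integer $m\ge a+1$.*

*Proof of Theorems A and C, and of Theorem B for $V\ge1/304$.* By [CCCJ] we may assume $q=0$. The following weights are admissible. In each row $\Phi(w_2)<3$, $\Phi(w_3)<6$ and $(a+2)/w_3=5/2$.

| $a+1$ | $(w_1,w_2,w_3)$ | $\Phi(w_1)<$ | $\Pi$ | applies when |
|---|---|---|---|---|
| 27 | $(6.75,\ 8.05,\ 11.2)$ | $1.333$ | $608.58$ | $V\ge1/304$ |
| 28 | $(7,\ 8.4,\ 11.6)$ | $1.314$ | $682.08$ | $V\ge1/341$ |
| 29 | $(7.3,\ 8.7,\ 12)$ | $1.320$ | $762.12$ | $V\ge1/381$ |
| 30 | $(7.6,\ 9,\ 12.4)$ | $1.326$ | $848.16$ | $V\ge1/420$ |

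The first row gives the assertion of Theorem B. The last row and [BDY1] give Theorem A.

For Theorem C, put $u=2m/7\ge4$ and take the weights $(u-1,u,3u/2)$. Then $a=m-1$ and $\Pi=6m^2(2m-7)/343$. Conditions (A1) and (A3) are linear inequalities in $u$, valid for $u\ge4$. We have $\Phi(w_1)=4/3$. The values $\Phi(w_2)$ and $\Phi(w_3)$ decrease with $u$, and equal $25/9$ and $49/6$ at $u=4$. ∎

We prove Theorem D in Sections 2–6 by cutting down log canonical (lc) centres through two very general points, as in [Ka2, He, HM, Ta, Ts]. The new ingredient is to measure singularities by unequal weights along very general flags. A centre in general position inherits the largest weights, and can then be cut even when its degree is small. A centre in special position moves in a larger family, which forces a larger genus or volume. Section 7 completes the proof of Theorem B.

## 2. Conventions and general position

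Assume $q=0$. Let $X$ be a $\mathbb Q$-factorial terminal minimal model of $Y$, and put $K=K_X$, so that $V=K^3$. The singular locus of $X$ is finite, and $\operatorname{Cl}(X)$ is countable. Let $\psi:X\to\bar X$ be the morphism to the canonical model. Let $X^\circ$ be the smooth open set on which $\psi$ is an isomorphism. Apart from Weil divisors in linear systems, divisors have rational coefficients.

We use Kawamata–Viehweg vanishing, adjunction and the Kollár–Shokurov connectedness theorem [KM], together with two further standard facts.

*Minimal centres* [Ka2, §1]. Let $D\ge0$, and let $(X,D)$ be lc but not klt at a smooth point $p$. Then one lc centre through $p$ is contained in all the others through $p$. It is normal at $p$.

*Kollár vanishing* [Ko1, Theorem 10.19]. Let $f:F\to B$ be a surjection from a smooth projective variety to a smooth curve. Let $N$ be an integral divisor with $N\sim_{\mathbb Q}K_F+\Theta+f^*H$. Assume that $\deg H>0$, and that $\Theta$ has simple normal crossing support and coefficients in $[0,1)$. Then $H^1(B,f_*\mathcal O_F(N))=0$.

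If $S$ is a prime divisor, a very general member of $|S|$ is prime. Indeed, the nonprime members form countably many closed subsets $|D_1|+|D_2|$, none of which contains $S$.

**Lemma 2.1.** *There is a subset $U\subset X^\circ$, the complement of countably many proper closed subsets, such that every $p\in U$ has the following properties.*

1. *The point $p$ is not a base point of any nonempty complete linear system on $X$, and the differential of the associated map has its generic rank at $p$.*
2. *The integral curves of geometric genus $g$ through $p$ form countably many families, each of dimension at most $g-2$.*

*Proof.* Part 1 follows from countability of $\operatorname{Cl}(X)$.

For part 2, fix a resolution $W\to X$ that is an isomorphism over $X^\circ$. The integral curves on $W$ are parametrized by countably many smooth locally closed subvarieties $T$ of the Hilbert scheme. We may assume that over each $T$ their normalizations form a smooth family $\mathcal C\to T$, with evaluation map $e:\mathcal C\to W$. Remove the closures of the images of the nondominant maps $e$. For dominant $e$, remove the closure of the locus where the fibres have dimension greater than $\dim T-2$. It remains to prove that $\dim T\le g$ when $e$ is dominant.

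Let $C$ be the fibre over a general $t\in T$. Let $N$ be the quotient of $e^*T_W|_C$ by the saturation of $T_C$. Since $K_W$ is big and the curves cover $W$, we have $K_W\cdot C\ge1$. Hence $\deg N\le2g-3$.

The map $T_tT\to H^0(C,N)$ is injective, since otherwise the image curve would be constant along the integral curves of a nonzero local vector field on $T$. Its image generates $N$ generically, because $e$ is dominant. Saturating a nonzero section therefore expresses $N$ as an extension of two line bundles, each with a nonzero section. Both have degree between $0$ and $2g-3$. Clifford's theorem gives
$$\dim T\le h^0(N)\le\tfrac12\deg N+2\le g+\tfrac12.\qquad∎$$

Until the end of Section 6, fix distinct points $x,y\in U$ and admissible weights with $V\Pi>2$. For $m\ge a+1$, we shall find a section of $mK$ that vanishes at exactly one of $x,y$. By Lemma 2.1(1), $\varphi_m$ is then defined and injective on $U$, hence birational.

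Choose algebraic local coordinates $z_1,z_2,z_3$ at each $p\in\{x,y\}$. For a curve $C$ through $p$ and smooth there, let $j_p(C)$ be the least $j\ge0$ such that $z_{3-j}|_C$ is a local parameter. For a divisor $S$ through $p$ and smooth there, let $i_p(S)$ be the least $i\ge0$ such that $z_{1+i}$ occurs in the linear part of its equation.

**Lemma 2.2.** *The coordinates can be chosen so that the following hold for every nonempty $I\subset\{x,y\}$.*

1. *If an integral curve $C$ of geometric genus $g$ contains $I$ and is smooth there, then $\sum_{p\in I}j_p(C)\le g-2$.*
2. *If a prime divisor $S$ contains $I$ and is smooth there, then $\sum_{p\in I}i_p(S)\le h^0(S)-2$.*
3. *If a prime divisor $S$ is singular at one of $x,y$, then $h^0(S)\ge4$. If the other point $p$ is a smooth point of $S$, then $h^0(S)\ge4+i_p(S)$.*

*Proof.* For a fixed curve, the cotangent frames at $x$ and $y$ with prescribed values of the $j_p$ form a locus of codimension $\sum j_p$. So for very general frames, all members of a given $n$-dimensional family satisfy $\sum j_p\le n$. The same holds for divisors and the $i_p$. We can impose this for countably many families at once. Lemma 2.1 now gives parts 1 and 2.

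For part 3, suppose that $S$ is singular at $x$. Then $h^0(S)\ge2$. If $|S|$ mapped $X$ onto a curve, that curve would be a line, because a very general member is prime. The map would have rank one at $x$, making $S$ smooth at $x$. Hence the map has rank at least two at $x$. The members of $|S|$ singular at $x$ therefore form a family of dimension at most $h^0(S)-4$. Apply the first paragraph to these families as well. ∎

Fix such coordinates. Let $v_p$ be the monomial valuation at $p$ with $v_p(z_k)=w_k$. It is a multiple of a divisorial valuation, and its log discrepancy is $a$. Writing $t_+=\max(t,0)$, we have
$$\operatorname{length}\bigl(\mathcal O_{X,p}/\{v_p\ge Nt\}\bigr)=\frac{N^3t_+^3}{6\Pi}+O(N^2).\tag{2.1}$$
Since $w_3\le2w_1$, a divisor $S$ through $p$ has $v_p(S)=w_{1+i_p(S)}$ if it is smooth at $p$. If it is singular at $p$, then $v_p(S)\ge2w_1$.

## 3. Degrees of moving surfaces

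The next proposition does not involve the weights.

**Proposition 3.1.** *Let $S$ be a prime divisor on $X$ with $h^0(S)=j+2\ge2$, and put $d=K^2\cdot S$. Then*
$$d(1+d/V)^2\ge2j+1.$$
*If $d\le3/4$, then also $d(1+d/V)^2\ge4/3$.*

*Proof.* Replace $S$ by a very general member of $|S|$. Let $\pi:W\to X$ be a resolution on which its strict transform $\tilde S$ is a smooth member of a free system. Put $Q=\pi^*K|_{\tilde S}$ and $M=\tilde S|_{\tilde S}$. Then $Q$ is nef and big with $Q^2=d$, the system $|M|$ is free, and $h^0(M)\ge j+1$.

By adjunction, $K_{\tilde S}-Q-M$ is $\mathbb Q$-linearly equivalent to an effective divisor. Thus $\tilde S$ is of general type. Let $\sigma:\tilde S\to S_0$ be its minimal model, and put $A=\sigma^*K_{S_0}$. Since $Q+M$ is nef, $A-Q-M$ is pseudoeffective.

*Step 1: we show that*
$$d(1+d/V)\ge K_{\tilde S}\cdot Q\ge A\cdot Q.\tag{3.1}$$
Take a general member $H$ of a free system $|kK|$. It is smooth and avoids the singular points of $X$. The curve $S\cap H$ is integral, and its normalization is a member of $|kQ|$ on $\tilde S$. Comparing their arithmetic genera by adjunction gives $K_{\tilde S}\cdot Q\le d+K\cdot S^2$. The Hodge index theorem on $H$ gives $K\cdot S^2\le d^2/V$. The second inequality in (3.1) holds because $Q$ is nef.

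*Step 2: we show that $A^2\ge2j+1$.* We may assume $j\ge1$. Since $A\cdot Q>0$, we have $A^2>A\cdot M$.

Let $N$ be a numerically nontrivial nef integral divisor with $A\cdot N<A^2$. The Hodge index theorem gives $(\sigma_*N)^2<A\cdot N$. By adjunction on $S_0$, these two integers have the same parity. Hence
$$A\cdot N\ge(\sigma_*N)^2+2\ge N^2+2.$$

If $|M|$ is composed with a pencil, then $M\equiv nN$ with $N$ a fibre and $n\ge j$, so $A\cdot M\ge2j$. Otherwise, Clifford's theorem on a general member of $|M|$ gives $M^2\ge2j-2$, and again $A\cdot M\ge2j$. This proves Step 2.

Since $(A\cdot Q)^2\ge A^2d$, the first assertion follows from (3.1).

*Step 3: the second assertion.* Choose a Weil divisor representing $K$ whose support does not contain $S$. The resulting representative of $Q$ has fractional coefficients only on curves lying over singular points of $X$. These curves have $Q$-degree zero.

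If they all have $A$-degree zero, then $A\cdot Q$ is a positive integer. In this case (3.1) gives $d(1+d/V)^2\ge1/d\ge4/3$.

Otherwise there is a curve $\Gamma$ with $Q\cdot\Gamma=0$ and $k=A\cdot\Gamma\ge1$. Let $\mu$ be the largest multiplicity of a point of $\Gamma_0=\sigma(\Gamma)$. Put
$$e=\max(3,\mu),\qquad N=\sigma^*(K_{S_0}+\Gamma_0/e).$$
Let $E_i$ be the total transforms of the exceptional curves of $\sigma$. Let $\mu_i\le\mu$ be the multiplicities of the strict transforms of $\Gamma_0$ at the corresponding centres. Then
$$K_{\tilde S}+\Gamma/e-N=\sum(1-\mu_i/e)E_i\ge0,$$
so $K_{\tilde S}\cdot Q\ge N\cdot Q>0$. Adjunction gives $\Gamma_0^2\ge\mu(\mu-1)-2-k$. Therefore
$$N^2\ge A^2+\frac{(2e-1)k+\mu(\mu-1)-2}{e^2}\ge\frac43.$$
By the Hodge index theorem, $(K_{\tilde S}\cdot Q)^2\ge\frac43d$. Now apply (3.1). ∎

**Corollary 3.2.** *If a prime divisor $S$ contains a nonempty set $I\subset\{x,y\}$ and is smooth there, then*
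$$K^2\cdot S>\frac1\Pi\sum_{p\in I}v_p(S).$$

*Proof.* Put $d=K^2\cdot S$, $\beta=\frac12\sum_{p\in I}v_p(S)$ and $i=\sum_{p\in I}i_p(S)$. Suppose that $d\le2\beta/\Pi$. Then $d/V<\beta$. Since $\Phi$ is convex on $[0,\infty)$ and $\Phi(0)=0$,
$$d(1+d/V)^2<\Phi(\beta)\le\frac12\sum_{p\in I}\Phi(w_{1+i_p(S)}).$$
By (A2), the right side is at most $2i+1$ if $i\ge1$, and at most $4/3$ if $i=0$. In the latter case we also have $d\le\Phi(w_1)/(1+w_1)^2\le1/3$. Since $h^0(S)\ge i+2$ by Lemma 2.2, both cases contradict Proposition 3.1. ∎

## 4. Avoiding singular surfaces

Fix a rational number $s>1$ with $V\Pi>2s^3$. The following volume estimate is in the spirit of [EKL] and [Ka2].

**Lemma 4.1.** *Let $S$ be a prime divisor that is singular at $x$ or at $y$. There is an effective $G\sim_{\mathbb Q}K$ with $v_x(G)\ge s$, $v_y(G)\ge s$ and $\operatorname{mult}_SG<s/a$.*

*Proof.* Write $b_p=v_p(S)$. Put $\rho_p=b_p-w_1$ if $S$ is singular at $p$, and $\rho_p=0$ otherwise.

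There is a member $S'\ne S$ of $|S|$ with $v_p(S')\ge b_p-\rho_p$ for both $p$. Indeed, this is one linear condition at a singular point of $S$, at most $1+i_p(S)$ conditions at a smooth point, and no condition at a point outside $S$. By Lemma 2.2(3), the solutions form a vector space of dimension at least two. Since $S'\sim S$ and $S'\ne S$, the divisor $S'$ does not contain $S$.

For rational $\theta$, define
$$n(\theta)=\inf\{\operatorname{mult}_SG:\ 0\le G\sim_{\mathbb Q}K,\ \ v_p(G)\ge s+\theta\rho_p\text{ for }p=x,y\}.$$
This function is convex and nondecreasing. By (2.1) it is finite near $0$. Suppose, for a contradiction, that $n(0)\ge s/a$.

Choose a supporting line, so that $n(\theta)\ge n(0)+k\theta$ for all $\theta$. Replacing $G$ by $G-\eta S+\eta S'$ shows that $n(-\eta)\le n(0)-\eta$ for small $\eta>0$. Hence $k\ge1$. Put
$$r_p=\rho_p/k\le\rho_p,\qquad t_p=s(1-r_p/a).$$
Letting $\theta$ increase to $(u-s/a)/k$, we obtain, for every real $u\ge0$ and every effective $G\sim_{\mathbb Q}K$,
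$$v_p(G)\ge t_p+ur_p\text{ for both }p\quad\Longrightarrow\quad\operatorname{mult}_SG\ge u.\tag{4.1}$$

For large divisible $N$, let $H_N(u)\subset H^0(NK)$ consist of the sections with $v_p\ge N(t_p+ur_p)$ for both $p$. By (4.1), these sections vanish to order at least $Nu$ along $S$. In particular, $H_N(u)=0$ for $u>V/(K^2\cdot S)$. Near $x$ and $y$, divide them by the $\lceil Nu\rceil$-th power of a local equation of $S$. For $u<u'$, formula (2.1) gives
$$\dim\frac{H_N(u)}{H_N(u')}\le\frac{N^3}{6\Pi}\sum_p\Bigl[(t_p+u'r_p-ub_p)_+^3-(t_p+ur_p-ub_p)_+^3\Bigr]+O(N^2).$$
Formula (2.1) also bounds the codimension of $H_N(0)$. Sum over a partition of a long interval starting at $0$, let $N\to\infty$, and then refine the partition. We obtain
$$V\Pi\le\sum_p\Bigl[(t_p)_+^3+3r_p\int_0^\infty\bigl(t_p-(b_p-r_p)u\bigr)_+^2\,du\Bigr].\tag{4.2}$$

If $r_p=0$, the corresponding term is $s^3$. Otherwise $b_p\ge2w_1$ and $b_p-r_p\ge w_1$. Put $\varrho=r_p/w_1$. By (A1), the term is
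$$(t_p)_+^3\,\frac{b_p}{b_p-r_p}\le s^3\Bigl(1-\frac{2\varrho}9\Bigr)_+^3\frac{b_p}{b_p-r_p}.$$

If $\varrho\le1$, the last fraction is at most $(1-\varrho/2)^{-1}$. Moreover $(1-2\varrho/9)^3\le1-\varrho/2$ on $[0,1]$, by convexity and because $(7/9)^3<1/2$.

If $\varrho\ge1$, the fraction is at most $1+\varrho$. The function $(1+\varrho)(1-2\varrho/9)_+^3$ is nonincreasing on $[1,\infty)$, and it is less than $1$ at $\varrho=1$.

Thus each term of (4.2) is at most $s^3$, contradicting $V\Pi>2s^3$. ∎

**Corollary 4.2.** *There is an effective $G\sim_{\mathbb Q}K$ with $v_x(G)\ge s$ and $v_y(G)\ge s$, in which every component singular at $x$ or $y$ has coefficient less than $s/a$.*

*Proof.* By (2.1), there is an effective $G_0\sim_{\mathbb Q}K$ satisfying the two valuation inequalities. For each of its components $S_i$ singular at $x$ or $y$, choose $G_i$ by Lemma 4.1. Take $N>a/s$ so divisible that $NG_0$ and all the $NG_i$ lie in $|NK|$. Let $NG$ be a general member of the linear system they span.

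The fixed components of this system are components of $G_0$, and $\operatorname{mult}_{S_i}G\le\operatorname{mult}_{S_i}G_i$. By Bertini's theorem, all nonfixed components of $G$ have coefficient $1/N$. ∎

## 5. Cutting down to a curve

A *configuration* consists of an effective divisor $D\sim_{\mathbb Q}\lambda K$, a nonempty set $I\subset\{x,y\}$ and a subvariety $Z\subsetneq X$ such that:

- at each point of $I$, the pair $(X,D)$ is lc with minimal lc centre $Z$;
- at the point of $\{x,y\}\setminus I$, if there is one, the pair is not lc.

Suppose that $(X,D)$ is klt at neither $x$ nor $y$, and is lc at one of them at least. Then $D$ becomes a configuration after adding an arbitrarily small effective divisor proportional to $K$. Only the case where the pair is lc at both points, with different minimal centres, needs an argument. Say $Z_x\not\subset Z_y$. Since $K_{\bar X}$ is ample, some pluricanonical divisor contains $Z_y$ but not $Z_x$. Adding a small multiple of it makes the pair non-lc at $y$. It preserves log canonicity and the lc centres at $x$. We call this step *adjusting* $D$.

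**Proposition 5.1.** *There are a configuration with $\dim Z\le1$ and a rational number $\vartheta$ with $0<\vartheta<a-\lambda$ such that*
$$\Bigl(X,\ D+\frac{\vartheta}{w_k}\operatorname{div}z_k\Bigr)\text{ is not lc at }p,\qquad\text{for all }p\in I,\ k=1,2,3.\tag{5.1}$$

*Proof.* Take $G$ from Corollary 4.2. Let $\lambda$ be the larger of its lc thresholds at $x$ and $y$, and put $D=\lambda G$. Since $v_p$ has log discrepancy $a$, we have $\lambda s\le a$. Thus every component of $D$ singular at $x$ or $y$ has coefficient less than one.

Adjust $D$. Because $s>1$, we keep the inequalities $v_p(D)>\lambda$. If $\dim Z\le1$, choose $\vartheta$ with $\max_{p\in I}(a-v_p(D))<\vartheta<a-\lambda$. Then $v_p$ has negative log discrepancy for the pair in (5.1), and we are done.

Otherwise $Z=S$ is a component of $D$ of coefficient one, so it is smooth at the points of $I$. Write $D=S+D'$. For $p\in I$, put $i=i_p(S)$. The two $z_k$ with $k\ne1+i$ are coordinates on $S$. Let $\bar v_p$ be the monomial valuation on $S$ that gives them their weights $w_k$. Its log discrepancy is $a-v_p(S)$.

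In these coordinates, the linear part of $z_{1+i}|_S$ involves only the $z_k$ with $k>1+i$. Its higher terms have weight at least $2w_1\ge w_{1+i}$. Hence $\bar v_p(h|_S)\ge v_p(h)$ for every $h\in\mathcal O_{X,p}$.

The condition $\bar v_p\ge Nt$ imposes $N^2t^2v_p(S)/(2\Pi)+O(N)$ linear conditions. By Serre vanishing on $\bar X$, for large divisible $N$ the restriction of $H^0(NK)$ to $S$ has dimension $N^2(K^2\cdot S)/2+O(N)$. Corollary 3.2 therefore gives an effective $B\sim_{\mathbb Q}K$, not containing $S$, with $\bar v_p(B|_S)>1$ for all $p\in I$.

Let $c$ be the largest of the lc thresholds of $B$ with respect to $(X,D)$ at the points of $I$. Let $p\in I$ be any point where $(X,D+cB)$ is lc. Both $S$ and some subvariety of $\operatorname{Supp}B$ are lc centres through $p$. So the minimal centre at $p$ has dimension at most one.

The log discrepancy of $\bar v_p$ for $(S,(D'+cB)|_S)$ is nonnegative by adjunction. It is less than
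$$a-v_p(S)-v_p(D')-c<a-\lambda-c.$$
Choose $\vartheta<a-\lambda-c$ greater than these log discrepancies, for all such $p$. By adjunction, (5.1) holds for $D+cB$ at these points. (If $z_k$ vanishes on $S$, it holds trivially.) Adjusting $D+cB$ finishes the proof. ∎

## 6. Proof of Theorem D

Take the configuration of Proposition 5.1. We apply tie-breaking [Ko2, Proposition 8.7.1], which is available because $K$ is pulled back from an ample class on $\bar X$ and $x,y\in X^\circ$. After an arbitrarily small perturbation of $D$, the pair is still lc near $I$, exactly one lc place $F$ has centre meeting $I$, and this centre is $Z$. The non-lc conditions and the inequality $\vartheta<a-\lambda$ are open, so they persist.

Let $L$ be a Weil divisor avoiding $x$ and $y$. We shall use $L\sim mK$ and $L\sim-K$. Take a log resolution $\pi:W\to X$ of all the divisors involved, on which $F$ appears, and write
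$$K_W+F+\Gamma=\pi^*(K+D),\qquad M_L=\lceil\pi^*L-\Gamma\rceil.$$
Then
$$M_L-F=K_W+\lceil\pi^*(L-K-D)\rceil.\tag{6.1}$$

The nonexceptional coefficients of $\Gamma$ are nonnegative, so $\pi_*\mathcal O_W(M_L)\subset\mathcal O_X(L)$. Over a neighbourhood of $I$, all coefficients of $\Gamma$ are less than one, so $M_L$ is effective there. If $\{x,y\}\setminus I$ is nonempty, its point lies in the image of a component of $\Gamma$ of coefficient greater than one. Every section of $\pi_*\mathcal O_W(M_L)$ vanishes at that point.

Let $m\ge a+1$. Then $m-1>\lambda$, so (6.1) and Kawamata–Viehweg vanishing give a surjection
$$H^0(W,M_L)\longrightarrow H^0(F,M_L|_F)\qquad(L\sim mK).\tag{6.2}$$

If $Z$ is a point $p$, then $I=\{p\}$. Lifting the constant function $1$ on $F$ gives a section of $mK$ that is nonzero at $p$ and zero at the other point.

Now suppose that $Z=C$ is a curve. It is smooth at the points of $I$. Let $\nu:\tilde C\to C$ be its normalization, of genus $g$, and let $f:F\to\tilde C$ be the induced morphism. We regard $I$ as a reduced divisor on $\tilde C$. Put
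$$\xi=K\cdot C>0,\qquad\omega_p=w_{3-j_p(C)},\qquad\Xi=\sum_{p\in I}\frac1{\omega_p},$$
and define
$$\mathcal F_L=f_*\mathcal O_F(M_L|_F),\qquad
\mathcal G_L=f_*\mathcal O_F\Bigl(\Bigl\lceil(\pi^*L-\Gamma)|_F-\sum_{p\in I}\frac{\vartheta}{\omega_p}f^*p\Bigr\rceil\Bigr).$$
These sheaves have the following three properties.

**(i)** *We have $\mathcal F_L\subset\mathcal O_{\tilde C}(\lfloor\nu^*L\rfloor)$, with equality near $I$.*

By (6.1) and relative vanishing, $\pi_*\mathcal O_W(M_L)\to\nu_*\mathcal F_L$ is surjective. So $\mathcal F_L$ is locally generated by restrictions to $C$ of rational functions $h$ with $\operatorname{div}h+L\ge0$. This gives the inclusion. Equality near $I$ holds because $M_L$ is effective there and $L$ avoids $I$.

**(ii)** *The sheaf $\mathcal G_L$ is a line bundle contained in $\mathcal F_L(-I)$.*

It is a subsheaf of $\mathcal F_L$, and the two agree away from $I$. Let $p\in I$, and let $z=z_{3-j_p(C)}$, which restricts to a local parameter on $C$. Consider the components of
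$$F+\Gamma+\frac{\vartheta}{\omega_p}\pi^*\operatorname{div}z$$
with coefficient at least one. By the connectedness theorem, their union is connected near $\pi^{-1}(p)$. It contains $F$, and by (5.1) it contains another component meeting $\pi^{-1}(p)$.

Hence some such component $F'\ne F$ meets $F$ over $p$. Its coefficient in $\Gamma$ is less than one, so it occurs in $\pi^*\operatorname{div}z$. Consequently some component of $f^{-1}(p)$ has coefficient at least one in $\Gamma|_F+(\vartheta/\omega_p)f^*p$. Local sections of $\mathcal G_L$ therefore vanish at $p$.

**(iii)** *If $\mathcal P$ is a line bundle on $\tilde C$ with $\deg\mathcal P+(L-K-D)\cdot C>\vartheta\Xi$, then $H^1(\mathcal G_L\otimes\mathcal P)=0$.*

This is Kollár vanishing, since $(\pi^*L-\Gamma)|_F\sim_{\mathbb Q}K_F+f^*\nu^*(L-K-D)$.

We claim that $\xi\ge\Xi$. Suppose not, and take $L\sim-K$. Then $\deg\nu^*L=-\xi<0$, so $\deg\lfloor\nu^*L\rfloor\le-1$. (This rounding plays the role of the rounded curve inequalities in [CC2] and [Yu, §2].) By (i) and (ii), $\deg\mathcal G_L\le-1-|I|$.

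The line bundle $\mathcal P=\mathcal O(K_{\tilde C})\otimes\mathcal G_L^{-1}$ has degree at least $2g-1+|I|$, and $H^1(\mathcal G_L\otimes\mathcal P)\ne0$. Using (iii), then (A3), then Lemma 2.2(1), we obtain
$$\begin{aligned}
2g-1+|I|&\le(2+\lambda)\xi+\vartheta\Xi<(a+2)\Xi\\
&\le\tfrac52|I|+2\sum_{p\in I}j_p(C)\le\tfrac52|I|+2g-4.
\end{aligned}$$
This says that $|I|>2$, which is absurd. The claim follows.

Finally, take $L\sim mK$. Then
$$(L-K-D)\cdot C=(m-1-\lambda)\xi\ge(a-\lambda)\Xi>\vartheta\Xi.$$
By (iii), $H^1(\mathcal G_L)=0$. By (ii), $H^1(\mathcal F_L(-I))=0$. So sections of $\mathcal F_L$ take arbitrary values at the points of $I$. Choose one that is nonzero at exactly one point of $I$, and lift it by (6.2). The resulting section of $mK$ vanishes at exactly one of $x,y$. This proves Theorem D. ∎

## 7. Threefolds with $\chi(\mathcal O)\le1$

To finish Theorem B, we may assume $q=0$ and $\chi(\mathcal O_X)=1$, by [CCCJ] and [CZ]. Write $R_l=H^0(X,lK)$ and $P_l=\dim R_l$.

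**Proposition 7.1.** *If $q=0$, $\chi(\mathcal O_X)=1$ and $V<1/304$, then $V=1/420$.*

*Proof.* **Step 1: small plurigenera.** Suppose that $P_l\ge2$ with $l\le9$. Since $q=0$, a general member of the moving part of $|lK|$ has a prime component $S$ with $h^0(S)\ge2$. We have $K^2\cdot S\le lV$, so Proposition 3.1 gives $l(l+1)^2V\ge4/3$.

If $P_9\ge3$, there are two possibilities. Either $h^0(S)\ge3$, and then $900V\ge3$. Or the system is composed with a pencil and $K^2\cdot S\le\frac92V$, and then $\frac92(\frac{11}2)^2V\ge\frac43$. Both contradict $V<1/304$. Hence
$$P_l\le1\ \ (l\le6),\qquad P_7\ge2\Rightarrow V\ge\tfrac1{336},\qquad P_9\le2.\tag{7.1}$$

**Step 2: baskets.** Let $B=\{(b,r)\}$ be the basket of $X$. Reid's formula [R] gives
$$V=6+2P_2-\sum_B\frac{b(r-b)}r,\qquad
P_{l+1}-P_l=\frac{l^2V}2-2+\sum_B\frac{\overline{lb}\,(r-\overline{lb})}{2r}\quad(l\ge2),\tag{7.2}$$
where the bar denotes the least nonnegative residue modulo $r$.

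We use the canonical unpacking $B^{(5)}$ of [CC1, §§2–3]. Its entries come from the sequence
$$(1,2),\ (2,5),\ (1,3),\ (1,4),\ (1,5),\ \dots$$
Let $n_{b,r}$ be their multiplicities, and put $\sigma=\sum_{r\ge5}n_{1,r}$. By [CC1, (3.8)–(3.10)],
$$\begin{aligned}
n_{1,2}&=3+6P_2-3P_3+P_4-2P_5+P_6+\sigma,\\
n_{2,5}&=2-P_3+2P_5-P_6-\sigma,\\
n_{1,3}&=2+2P_2+3P_3-3P_4-P_5+P_6+\sigma,\\
n_{1,4}&=1-3P_2+P_3+2P_4-P_5-\sigma,\\
P_7&=-3P_2-P_3+P_4+P_5+P_6-2\sigma+n_{1,5}.
\end{aligned}$$

The basket $B$ is obtained from $B^{(5)}$ by merging disjoint groups of entries. Each group consists of $i$ copies of a pair $(b,r)$ and $i'$ copies of a neighbour $(b',r')$ in the sequence. It is replaced by $(ib+i'b',\,ir+i'r')$, and this lowers the volume by
$$\frac{ii'}{rr'(ir+i'r')}.\tag{7.3}$$

If $P_2=1$, then $P_4=P_6=1$ by (7.1). The inequality $n_{1,4}\ge0$ then gives $P_5\le P_3$, and the last formula gives $P_7<0$. Hence $P_2=0$. Substitution shows that the volume $V_5\ge V$ of $B^{(5)}$ satisfies
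$$60V_5=1-3P_3+P_5+2P_6-\sum_{r\ge5}\Bigl(13-\frac{60}r\Bigr)n_{1,r}.$$

Here $P_3,\dots,P_6\in\{0,1\}$. Positivity of $V_5$ and nonnegativity of the multiplicities leave the eleven rows below. In each row, we subtract the losses (7.3) for all possible mergers. The fourth column lists every resulting volume in $(0,1/304)$. As a check, the last column gives the least resulting volume above that interval.

| $P_3,P_4,P_5,P_6$ | $n_{1,2},n_{2,5},n_{1,3},n_{1,4},n_{1,5},n_{1,6}$ | $60V_5$ | $0<V<1/304$ | next volume |
|---|---|---|---|---|
| 0, 0, 0, 0 | 3, 2, 2, 1, 0, 0 | 1 | $1/420$ | $1/220$ |
| 0, 0, 0, 1 | 4, 1, 3, 1, 0, 0 | 3 | $1/390$ | $1/286$ |
| 0, 0, 0, 1 | 5, 0, 4, 0, 1, 0 | 2 | none | $1/30$ |
| 0, 0, 1, 0 | 1, 4, 1, 0, 0, 0 | 2 | none | $1/156$ |
| 0, 0, 1, 1 | 2, 3, 2, 0, 0, 0 | 4 | none | $2/77$ |
| 0, 1, 0, 1 | 5, 1, 0, 3, 0, 0 | 3 | none | $1/60$ |
| 0, 1, 0, 1 | 6, 0, 1, 2, 1, 0 | 2 | none | $1/63$ |
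| 0, 1, 1, 1 | 4, 2, 0, 1, 1, 0 | 3 | $2/693$ | $1/180$ |
| 0, 1, 1, 1 | 4, 2, 0, 1, 0, 1 | 1 | $1/420$ | $1/60$ |
| 0, 1, 1, 1 | 5, 1, 1, 0, 2, 0 | 2 | $1/390$ | $1/165$ |
| 1, 1, 1, 1 | 0, 2, 2, 3, 0, 0 | 1 | $1/660$ | $1/220$ |

The rows with volumes $2/693$ and $1/660$ have $P_7=2$, contrary to (7.1). In the tenth row, $B=\{(1,2),(6,13),(1,3),2\times(1,5)\}$. Here (7.2) gives $P_9=3$, again contrary to (7.1).

It remains to exclude the second row. There $B=\{(6,13),(1,3),(3,10)\}$, $V=1/390$, and
$$(P_2,P_3,\dots,P_{16})=(0,0,0,0,1,1,1,2,2,2,2,3,2,3,3).\tag{7.4}$$

**Step 3: in this case $|9K|$, $|10K|$ and $|16K|$ have no fixed component on $\bar X$.**

Let $M$ be the moving part of $|jK|$ on $X$, where $j\in\{9,10,16\}$. The non-Gorenstein points of $X$ have pairwise coprime indices $3$, $10$ and $13$. At a terminal threefold point, every $\mathbb Q$-Cartier Weil divisor is locally linearly equivalent to a multiple of $K$ [Ka1, Corollary 5.2]. Hence $M\sim iK+N$ for an integer $i$ and a Cartier divisor $N$.

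Since $N$ is a difference of very ample divisors avoiding the singular points, $K^2\cdot N$ and $K\cdot N^2$ are integers. Changing $i$ by a multiple of $390$, we arrange that $K^2\cdot N=0$. Then $0<i\le j$. The Hodge index theorem gives $K\cdot N^2\le0$, whereas
$$0\le K\cdot M^2=\frac{i^2}{390}+K\cdot N^2.$$
Since $i^2<390$, we obtain $K\cdot N^2=0$.

Let $H\subset\bar X$ be a general very ample pluricanonical divisor. The surface $\tilde H=\psi^{-1}(H)$ is smooth, and it is regular by vanishing. By the Hodge index theorem, $N|_{\tilde H}$ is numerically trivial, hence torsion. The restriction $\operatorname{Cl}(\bar X)\to\operatorname{Cl}(H)$ is injective [RS, Theorem 1]. Thus $\tau=\psi_*N$ is torsion. We claim that
$$h^0(\bar X,lK+n\tau)=P_l\qquad(l\ge2,\ n\in\mathbb Z).\tag{7.5}$$

A multiple of $N$ is linearly equivalent to a $\psi$-exceptional divisor $E$. Since $E|_{\tilde H}\equiv0$, negative definiteness shows that $E$ is contracted to a finite set $\Sigma$. Each point of $\Sigma$ is the centre of a crepant divisor. By the relative base point free theorem, a Cartier divisor that is numerically trivial over an open subset of $\bar X$ descends to that subset. In particular, $N$ descends away from $\Sigma$.

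Put $\delta_n(l)=\chi(\bar X,lK+n\tau)-\chi(\bar X,lK)$ for $l\in\mathbb Z$. On $X$, the difference $\chi(lK+nN)-\chi(lK)$ is independent of $l$. This follows from Riemann–Roch, because $N$ is Cartier and $K^2\cdot N=K\cdot N^2=0$. Also $R\psi_*\mathcal O_X(lK)=\mathcal O_{\bar X}(lK)$.

Thus $\delta_n(l)$ differs from a constant by a signed sum of lengths of sheaves supported on $\Sigma$. These sheaves are the higher direct images of $\mathcal O_X(lK+nN)$ and the cokernel of $\psi_*\mathcal O_X(lK+nN)\to\mathcal O_{\bar X}(lK+n\tau)$. At each point of $\Sigma$, their lengths are periodic in $l$, with period the local index of $\bar X$.

By the descent property above, this index is the least common multiple of a subset of $\{3,10,13\}$. A canonical threefold point that is the centre of a crepant divisor has index at most six [Kk, Theorem 1.1]. So the index divides three, and $\delta_n$ has period three.

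For $l\ge2$, vanishing gives $\delta_n(l)=h^0(lK+n\tau)-P_l$. As $P_2=P_3=P_4=0$, periodicity shows that $\delta_n\ge0$ everywhere. Serre duality gives $\delta_n(l)=-\delta_{-n}(1-l)$. Hence $\delta_n=0$, proving (7.5). By doubling, no class $K+n\tau$ is effective either.

Applying this to $\psi_*M\sim iK+\tau$ gives $i\ge2$ and $P_i\ge P_j$. By (7.4), $0\le j-i\le3$. The fixed part of $|jK|$ on $\bar X$ is an effective divisor of class $(j-i)K-\tau$. By (7.5), this forces $j=i$. The fixed part is then effective and torsion, hence zero.

**Step 4: the contradiction.** Let $s_6$ and $s_7$ span $R_6$ and $R_7$. The spaces $s_7R_9$ and $s_6R_{10}$ are planes in the three-dimensional space $R_{16}$. By Step 3, their fixed divisors on $\bar X$ are $\operatorname{div}s_7$ and $\operatorname{div}s_6$. So the planes are distinct and span $R_{16}$.

Since $|16K|$ has no fixed component on $\bar X$, the divisors of $s_6$ and $s_7$ have no common component. The two planes meet, so $s_7h=s_6h'$ for some nonzero $h\in R_9$ and $h'\in R_{10}$. Then $h/s_6$ is a nonzero element of $R_3$, contradicting $P_3=0$. ∎

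*End of the proof of Theorem B.* By Proposition 7.1, only $V=1/420$ with $\chi(\mathcal O_X)=1$ remains. By [BDY2, Theorem 1.1], $\bar X$ is then a normal hypersurface of degree $46$ in $\mathbb P(4,5,6,7,23)$. It meets the coordinate torus, and $K_{\bar X}=\mathcal O(1)$ by adjunction. Write the coordinates as $x_4,x_5,x_6,x_7,x_{23}$.

Every integer at least four is a sum of numbers from $\{4,5,6,7\}$. For $m\ge27$, the ratios of monomials of degree $m$ therefore include
$$\frac{x_5^2}{x_4x_6},\qquad\frac{x_4x_7}{x_5x_6},\qquad\frac{x_6^2}{x_4^3},$$
as well as a Laurent monomial of degree one in $x_{23}$. These four ratios generate the character lattice of the torus. Hence $\varphi_m$ is birational. Optimality is shown by $X_{46}$, on which no monomial of degree $26$ involves $x_{23}$. ∎
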